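# Localization and descent for the $K$-theory of wild quotient stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krishna and Ravi proved localization and Nisnevich descent for the $K$-theory of quotient stacks $[Y/G]$ with the resolution property, when $G$ is linearly reductive or the characteristic is zero. We treat all affine algebraic groups in all characteristics, and $\mathrm{GL}_n$-quotients over $\mathbb Z$. The theorems hold after inverting the classes of the Steinberg modules. This is optimal: a localization of the representation ring of $\mathrm{GL}_n$ gives these theorems if and only if it inverts those classes. For wild Deligne–Mumford quotient stacks in characteristic $p$ it suffices to invert $p$.

## 1. Introduction

Stacks are algebraic, quasi-compact and quasi-separated, and closed subsets have quasi-compact complement. We write $K(X)$ for the nonconnective $K$-theory of $\operatorname{Perf}(X)$.

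### Known results

Following Krishna and Ravi, call an affine algebraic group over a field *nice* if it is linearly reductive or the characteristic is zero. Their main theorem [KR, Theorem 1.1] extends work of Thomason and Trobaugh [TT]. It gives localization, excision, Nisnevich descent and descent for regular blow-ups for nice quotient stacks with the resolution property. It has since been improved as follows.

* Excision [HK, §3.1] and the projective bundle and regular blow-up formulas [BS], [Kh] hold for all stacks.
* Hoyois and Krishna [HK] proved localization and Nisnevich descent for perfect stacks with enough perfect complexes of given support. By Hall and Rydh [HR1], this covers all locally resolvable stacks (defined below) of **finite cohomological dimension**.
* Suppose the diagonal is affine and the stabilizers are extensions of tame finite groups by groups of multiplicative type. Then homotopy $K$-theory $KH$ satisfies cdh descent [HK], and Weibel's vanishing conjecture holds [BKRS]. Levy and Sosnilo [LS] extended nil-invariance of truncating invariants to further stacks.

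Thus two of the four assertions of [KR, Theorem 1.1] are still restricted to finite cohomological dimension. In characteristic $p$ this excludes every stack with a stabilizer containing $\mathbb Z/p$ or $\alpha_p$, such as a quotient by $\mathrm{GL}_2$ with a fixed point. The known proofs use compact generation, and $B\mathbb G_a$ has no nonzero compact objects in characteristic $p$ [HNR]. To my knowledge, localization for such stacks was known only in the regular case, through Thomason's $G$-theory [T].

### New results

Call a stack *resolvable* if its diagonal is affine and every quasi-coherent sheaf is a quotient of a direct sum of vector bundles. Call $X$ *locally resolvable* if there is a representable, separated, quasi-finite, faithfully flat, finitely presented map $X'\to X$ with $X'$ resolvable.

Examples are all quotient stacks with the resolution property in the sense of [KR], and all stacks with quasi-finite separated diagonal. So is $[Y/G]$ for any geometrically normal variety $Y$ and any affine algebraic group $G$ [HR1, §9].

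Let $T\subset B\subset\mathrm{GL}_n$ be the diagonal and upper triangular subgroups, so that $R(\mathrm{GL}_n)\subset R(T)=\mathbb Z[x_1^{\pm1},\dots,x_n^{\pm1}]$. For a prime power $q$, let $\mathrm{St}_q$ be the dual Weyl module over $\mathbb Z$ of highest weight $(q-1)\rho$, where $\rho=(n-1,\dots,1,0)$. Its class is
$$[\mathrm{St}_q]=\prod_{i<j}\frac{x_i^q-x_j^q}{x_i-x_j}.\tag{1}$$
For a stack $X$ over $B\mathrm{GL}_n$, the symbol $[\mathrm{St}^{-1}]$ means inverting $[\mathrm{St}_q]$ for all powers $q$ of the primes **not invertible on $X$**. In characteristic zero nothing is inverted.

**Theorem A.** *Let $X$ be a locally resolvable stack with a representable map to $B\mathrm{GL}_{n,\mathbb Z}$. Let $Z\subset X$ be closed, with complement $U$.*

1. *There is a fibre sequence*
$$K(X\text{ on }Z)[\mathrm{St}^{-1}]\to K(X)[\mathrm{St}^{-1}]\to K(U)[\mathrm{St}^{-1}].$$
2. *The functor $K(-)[\mathrm{St}^{-1}]$ takes Nisnevich squares over $X$ to cartesian squares.*
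3. *For every $P\in\operatorname{Perf}(U)$ there is a tensor product $S$ of these Steinberg modules such that $S\otimes(P\oplus P[1])$ extends to a perfect complex on $X$.*

Every $[Y/G]$ with $G$ an affine algebraic group has a representable map to some $B\mathrm{GL}_n$. So all four assertions of [KR, Theorem 1.1] hold for $K[\mathrm{St}^{-1}]$ with no hypothesis on $G$. We prove a more general statement, Theorem 4.3, which also contains the integral theorem for nice groups.

The localization in Theorem A cannot be improved. Say that a theory satisfies *Mayer–Vietoris for $G$* if it gives a cartesian square for every cover of $[Y/G]$ by two opens, whenever $Y$ is an affine $G$-scheme of finite type.

**Theorem B.** *Let $k$ be a field of characteristic $p>0$.*

1. *For a multiplicative set $\Sigma\subset R(\mathrm{GL}_n)$ the following are equivalent:*
   * *(a) $\Sigma^{-1}K$ has localization sequences for all quasi-affine $\mathrm{GL}_n$-schemes of finite type over $k$;*
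   * *(b) $\Sigma^{-1}K$ satisfies Mayer–Vietoris for $\mathrm{GL}_n$;*
   * *(c) every $[\mathrm{St}_{p^s}]$ is a unit in $\Sigma^{-1}R(\mathrm{GL}_n)$.*
2. *For an affine algebraic $k$-group scheme $G$, the theory $K$ satisfies Mayer–Vietoris for $G$ if and only if $G$ is linearly reductive.*

In particular, localization and Zariski descent fail for $\mathrm{GL}_2$ even with rational coefficients.

The same localization reduces $\mathrm{GL}_n$ to its torus, for arbitrarily singular spaces.

**Theorem C.** *Let $Y$ be an algebraic space over $\mathbb F_p$ with a $\mathrm{GL}_n$-action, such that $X=[Y/\mathrm{GL}_n]$ is locally resolvable. Then*
$$R(T)\otimes_{R(\mathrm{GL}_n)}K_*(X)[\mathrm{St}^{-1}]\xrightarrow{\ \sim\ }K_*([Y/T])[\mathrm{St}^{-1}].$$

This gives cdh descent, nil-invariance and Weibel vanishing statements (Corollary 5.2). For two important classes of stacks the Steinberg modules disappear from the statements.

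**Corollary D.** *Let $k$ have characteristic $p$. Let $X$ be either a separated Deligne–Mumford quotient stack of finite type over $k$, or a locally resolvable $[Y/G]$ with $G$ unipotent. Then Theorem A(1) and (2) hold for $K(-)[1/p]$.*

The main idea is to replace $\mathcal O_X$ by an infinite tensor product $A$ of the algebras $\operatorname{End}(\mathrm{St}_q)$. Modules over $A$ have bounded cohomology, and the $K$-theory of compact $A$-modules is $K(X)[\mathrm{St}^{-1}]$. The use of large Steinberg modules to kill cohomology goes back to Haboush [Ha] and Cline–Parshall–Scott–van der Kallen [CPSK]. Inverting classes by an infinite tensor product of matrix algebras is familiar from UHF algebras in operator $K$-theory.

## 2. Quoted results

Let $D(X)$ be the stable $\infty$-category of quasi-coherent complexes. Functors are derived. A *Nisnevich square* over $X$ is the cartesian square given by an open $U\subset X$ and a representable separated étale map $X'\to X$ that is an isomorphism over $(X\setminus U)_{\rm red}$. We use the following facts.

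**(F1)** The $t$-structure on $D(X)$ is left complete. Cohomology commutes with filtered colimits of uniformly bounded below complexes. For representable $f$, the functor $f_*$ has finite cohomological dimension and satisfies the projection formula and flat base change [HR1, §§1, 2, 4]. If $X$ has affine diagonal, bounded below objects of $D(X)$ are represented by complexes of quasi-coherent sheaves [Lu, Theorem 3.8].

**(F2)** $D$ and $\operatorname{Perf}$ take Nisnevich squares to cartesian squares [HK, §3.1].

**(F3)** (Neeman [N, Theorem 2.1].) Let $\mathcal T$ be compactly generated. Any set of compact generators thickly generates $\mathcal T^c$. Let $\mathcal T'$ be a localizing subcategory generated by objects of $\mathcal T^c$. Then $\mathcal T^c/\mathcal T'^c\to(\mathcal T/\mathcal T')^c$ is fully faithful, and its image contains $P\oplus P[1]$ for every $P$.

**(F4)** (Dévissage, Rydh and Hall–Rydh [HR2, Theorem D′].) Let $\mathbf E$ be the category of stacks that are representable, separated, quasi-finite, flat and finitely presented over $X$. Let $\mathbf D\subset\mathbf E$ be a class with three properties:

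* it passes from target to source along maps of $\mathbf E$;
* it passes from source to target along finite flat surjections in $\mathbf E$;
* it contains the base of a Nisnevich square whenever it contains the other vertices.

If some member of $\mathbf D$ surjects onto $X$, then $X\in\mathbf D$.

**(F5)** Resolvability, and hence local resolvability, ascends along quasi-affine maps and projective bundles [Gr].

Finally, $K$ commutes with filtered colimits. It takes sequences of categories that are exact up to direct summands to fibre sequences.

## 3. Taming a stack

Let $\mathcal S$ be a countable set of vector bundles of everywhere positive rank on $X$. Choose a sequence $V_1,V_2,\dots$ in $\mathcal S\cup\{\mathcal O\}$ in which every member occurs infinitely often. Put
$$S_m=V_1\otimes\cdots\otimes V_m,\qquad A_m=\mathcal End(S_m),\qquad A=\operatorname{colim}_m A_m=\bigotimes_{i\ge1}\mathcal End(V_i).$$
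Then $A$ is a flat quasi-coherent algebra. We have $A=A_m\otimes A_{>m}$, where $A_{>m}=\bigotimes_{i>m}\mathcal End(V_i)$. Reordering the factors gives $A_{>m}\cong A$.

**Definition 3.1.** The set $\mathcal S$ *tames* $X$ if there is $d$ such that $H^i(X,F\otimes A)=0$ for all $i>d$ and all quasi-coherent sheaves $F$.

The empty set tames $X$ exactly when $X$ has finite cohomological dimension. If $\mathcal S$ tames $X$, so does any larger set. If $f:X'\to X$ is representable, then $f^*\mathcal S$ tames $X'$, because $R\Gamma(X',F\otimes f^*A)=R\Gamma(X,f_*F\otimes A)$ and $f_*$ has finite cohomological dimension.

**Proposition 3.2.** *Let $\Lambda\subset\mathbb Q$ be a subring. The modules $\mathrm{St}_q$, for $q$ a power of a prime not invertible in $\Lambda$, tame $B\mathrm{GL}_{n,\Lambda}$.*

*Proof.* Write $G=\mathrm{GL}_n$, and let $p$ be a prime not invertible in $\Lambda$. We first recall why, for a finite-dimensional $G_{\mathbb F_p}$-module $M$,
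$$H^i(G,M\otimes\operatorname{End}(\mathrm{St}_q))=0\qquad(i>0,\ q=p^s\gg0).\tag{2}$$
Take $q$ so large that $\mu+(q-1)\rho$ is dominant for every weight $\mu$ of $M$. By the tensor identity and Kempf's vanishing theorem [J, I.3.6, II.4.5], $M\otimes\mathrm{St}_q$ is filtered by dual Weyl modules. Over $\mathbb F_p$ the module $\mathrm{St}_q$ is simple [J, II.3.18], so it is also a Weyl module. Higher Ext groups from Weyl modules to dual Weyl modules vanish [J, II.4.13]. This proves (2).

Now let $M$ be any $G$-module killed by $p$, and let $i>0$. A class in $H^i(G,M\otimes A)$ comes from $H^i(G,M'\otimes A_m)$ for some $m$ and some finite-dimensional $M'\subset M$. Choose $q$ as in (2) for $M'\otimes A_m$, and choose $l>m$ with $V_l=\mathrm{St}_q$. The map $M'\otimes A_m\to M\otimes A$ factors through $M'\otimes A_m\otimes\operatorname{End}(V_l)$, so the class is zero.

Taking extensions and filtered colimits, we get $H^{>0}(G,M\otimes A)=0$ for all torsion modules $M$. The same holds for $\mathbb Q$-vector spaces, since $G_{\mathbb Q}$ is linearly reductive. For general $M$, the map $M\to M\otimes\mathbb Q$ has torsion kernel and cokernel. Hence $d=1$ works. ∎

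## 4. Proof of Theorem A

Assume that $\mathcal S$ tames $X$. Let $D(X,A)$ be the category of right $A$-modules in $D(X)$. Let $D_Z(X,A)$ consist of the modules that vanish off $Z$. Define
$$\mathcal C_Z(X)=\operatorname{colim}\Big(\operatorname{Perf}_Z(X)\xrightarrow{\otimes V_1}\operatorname{Perf}_Z(X)\xrightarrow{\otimes V_2}\cdots\Big),\qquad\mathcal C(X)=\mathcal C_X(X).$$
These stable categories are idempotent complete, being filtered colimits of idempotent complete ones. Moreover
$$K(\mathcal C_Z(X))=K(X\text{ on }Z)[\mathcal S^{-1}].\tag{3}$$

Consider the functors
$$\Phi_m:D(X)\to D(X,A),\qquad\Phi_m(P)=(P\otimes S_m^\vee)\otimes_{A_m}A=P\otimes S_m^\vee\otimes A_{>m}.$$
Since $\mathcal End(V)=V\otimes V^\vee$ as a right module over itself, $\Phi_m(P)=\Phi_{m+1}(P\otimes V_{m+1})$. So the $\Phi_m$ define a functor $\Phi:\mathcal C(X)\to D(X,A)$. The $\Phi_m$ commute with pullback and pushforward along representable maps.

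**Lemma 4.1.** *The functor $\Phi$ is fully faithful and takes values in compact objects.*

*Proof.* Let $M\in D^{\le0}(X)$. By flatness of $A$ and left completeness,
$$R\Gamma(X,M\otimes A)=\lim_rR\Gamma(X,(\tau^{\ge-r}M)\otimes A).$$
Each term lies in degrees $\le d$, so the limit lies in degrees $\le d+1$. After increasing $d$ we therefore have
$$H^i(X,M\otimes A)=0\qquad(i>d,\ M\in D^{\le0}(X)).\tag{4}$$
Thus, for arbitrary $M$, the group $H^i(X,M\otimes A)$ depends only on $\tau^{\ge i-d}M$. By (F1), $R\Gamma(X,-\otimes A)$ commutes with all direct sums. The same holds for $A_{>m}\cong A$.

The functor $P\mapsto P\otimes S_m^\vee$ is the Morita equivalence $D(X)\simeq D(X,A_m)$. So $\Phi_m$ has right adjoint $\Psi_m(M)=M\otimes_{A_m}S_m$, which preserves sums. For perfect $P$ we get
$$\operatorname{map}_A(\Phi_mP,M)=R\Gamma(X,P^\vee\otimes\Psi_mM).$$
Now $\Psi_mM$ is an $A_{>m}$-module. The unit and the action make it a natural retract of $\Psi_mM\otimes A_{>m}$ in $D(X)$. Hence $\operatorname{map}_A(\Phi_mP,-)$ is a retract of a functor that preserves sums, and $\Phi_mP$ is compact.

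For perfect $P,Q$ at stage $m$ we have $\Psi_m\Phi_mQ=Q\otimes A_{>m}$. The map induced by $\Phi$ on mapping spectra is
$$\operatorname{colim}_lR\Gamma\big(X,P^\vee\otimes Q\otimes\mathcal End(V_{m+1}\otimes\cdots\otimes V_l)\big)\to R\Gamma(X,P^\vee\otimes Q\otimes A_{>m}).$$
The system is uniformly bounded, so this is an equivalence by (F1). ∎

We regard $\mathcal C(X)$ as a thick subcategory of $D(X,A)$. The lemma, applied to $X\setminus Z$, shows that $\mathcal C_Z(X)=\mathcal C(X)\cap D_Z(X,A)$.

Say that $X$ has property **(G)** if, for every closed $Z$, the right orthogonal of $\mathcal C_Z(X)$ in $D_Z(X,A)$ is zero. In that case $D_Z(X,A)$ is compactly generated, and its compact objects are exactly $\mathcal C_Z(X)$.

**Proposition 4.2.** *If $X$ is locally resolvable and tamed by $\mathcal S$, then $X$ has property (G).*

*Proof.* We follow the pattern of Hall and Rydh [HR1].

*Step 1: resolvable stacks.* Let $X$ be resolvable, and let $M\in D(X,A)$ have $\mathcal H^0(M)\ne0$. Represent $\tau^{\ge-d}M$ by a complex of quasi-coherent sheaves. Some vector bundle $E$ maps to its degree-zero cycles with nonzero image in $\mathcal H^0(M)$.

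The complex $\tau^{<-d}M$ is a retract of $(\tau^{<-d}M)\otimes A$. So (4) gives $H^1(X,E^\vee\otimes\tau^{<-d}M)=0$, and $E\to\tau^{\ge-d}M$ lifts to $M$. Thus $\operatorname{Hom}_A(\Phi_0E,M)\neq0$. This shows that the objects $\Phi_0E$ generate $D(X,A)$.

Given $Z$, resolvability and quasi-compactness of $X\setminus Z$ provide a vector bundle $E'$ and a map $E'\to\mathcal O$ with vanishing locus $Z$. Let $Q$ be its Koszul complex. If $M\in D_Z(X,A)$ is right orthogonal to all $\Phi_0(E\otimes Q^\vee)$, then $Q\otimes M=0$.

This forces $M=0$. Indeed, locally $Q$ is a tensor product of cones of functions vanishing on $Z$. Such a function cannot act invertibly on a nonzero complex supported on $Z$.

*Step 2: finite flat covers.* Let $f:X'\to X$ be finite locally free and surjective, and suppose $X'$ has (G). Then $f_*$ maps $\mathcal C_{f^{-1}Z}(X')$ into $\mathcal C_Z(X)$. Its right adjoint $f^!$ on $A$-modules satisfies $f_*f^!M=(f_*\mathcal O)^\vee\otimes M$, so $f^!$ is conservative and respects supports. If $M\in D_Z(X,A)$ is right orthogonal to $\mathcal C_Z(X)$, then $f^!M=0$ by (G) for $X'$. So $M=0$.

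*Step 3: Nisnevich squares.* Let $j:U\to X$ and $f:X'\to X$ form a Nisnevich square. Suppose that $U$, $X'$ and $U'=f^{-1}U$ have (G). By (F2), both $D(-,A)$ and $\mathcal C(-)$ take the square to a cartesian square. For $\mathcal C$ this uses that filtered colimits commute with pullbacks.

Fix $Z$ and put $Z_0=Z\setminus U$. Then $f^*$ identifies $\mathcal C_{Z_0}(X)\subset D_{Z_0}(X,A)$ with the corresponding pair on $X'$. So $\mathcal C_{Z_0}(X)$ generates $D_{Z_0}(X,A)$.

Let $M\in D_Z(X,A)$ be right orthogonal to $\mathcal C_Z(X)$. The fibre of $M\to j_*j^*M$ is supported on $Z_0$ and right orthogonal to $\mathcal C_{Z_0}(X)$. Hence $M=j_*j^*M$.

Let $P\in\mathcal C_{Z\cap U}(U)$. Apply (F3) to $D_{f^{-1}Z_0}(X',A)\subset D_{f^{-1}Z}(X',A)$, whose quotient is $D_{f^{-1}Z\cap U'}(U',A)$. It shows that $(P\oplus P[1])|_{U'}$ extends to $\mathcal C_{f^{-1}Z}(X')$. By gluing, $P\oplus P[1]$ extends to $\mathcal C_Z(X)$. Therefore $\operatorname{map}_A(P,j^*M)=0$ for all $P$. So $j^*M=0$, and $M=0$.

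*Step 4: conclusion.* In (F4), let $\mathbf D$ consist of those $X'\in\mathbf E$ such that every stack quasi-affine over $X'$ has (G). All these stacks are tamed by $\mathcal S$. Maps in $\mathbf E$ are quasi-affine by Zariski's main theorem, which gives the first condition of (F4). The other two follow from Steps 2 and 3 after base change. A resolvable cover of $X$ lies in $\mathbf D$ by Step 1 and (F5). So $X\in\mathbf D$. ∎

**Theorem 4.3.** *Let $X$ be locally resolvable and tamed by $\mathcal S$. Then the three assertions of Theorem A hold with $\mathcal S$ in place of the Steinberg modules.*

*Proof.* The functor $j^*:D(X,A)\to D(U,A)$ has kernel $D_Z(X,A)$ and a fully faithful right adjoint. By Proposition 4.2 and (F3), the sequence
$$\mathcal C_Z(X)\to\mathcal C(X)\to\mathcal C(U)$$
is exact up to direct summands. Together with (3), this gives the first assertion.

For the second, $X'$ is quasi-affine over $X$, hence locally resolvable. The localization sequences of $X$ and $X'$ have the same fibre by (F2).

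For the third, (F3) shows that $P\oplus P[1]$, placed at stage $0$, is isomorphic in $\mathcal C(U)$ to the restriction of an object of $\mathcal C(X)$. The object and the isomorphism exist at some finite stage $m$. Take $S=S_m$. ∎

Theorem A follows from Theorem 4.3 and Proposition 3.2. The case $\mathcal S=\emptyset$ recovers the known theorem for locally resolvable stacks of finite cohomological dimension.

## 5. Reduction to the torus

Write $K^{\mathcal S}=K[\mathcal S^{-1}]$. The next argument is a twisted form of the Frobenius–Verschiebung proof that $NK$ is $p$-primary torsion in characteristic $p$, due to Stienstra and Weibel (see [W]).

**Proposition 5.1.** *Let $X$ be locally resolvable over $\mathbb F_p$ and tamed by $\mathcal S$. Let $0\to\mathcal O\xrightarrow{s}E\to L\to0$ be exact, with $L$ a line bundle, and let*
$$W=\operatorname{Spec}\big(\operatorname{Sym}(E)/(s-1)\big).$$
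*Suppose that $1+[L]+\dots+[L]^{q-1}$ is a unit in $K_0^{\mathcal S}(X)$ for every power $q$ of $p$. Then $K^{\mathcal S}(X)\to K^{\mathcal S}(W)$ is an equivalence.*

*Proof.* Let $0\to\mathcal O\to E_r\to L^{p^r}\to0$ be the $r$-th Frobenius pullback of the sequence. Let $\pi_r:\mathbb P_r=\operatorname{Proj}\operatorname{Sym}E_r\to X$. The section of $E_r$ cuts out a section $\sigma_r:X\to\mathbb P_r$. Its complement is denoted $W_r$, so $W_0=W$.

The relative Frobenius $f:\mathbb P_r\to\mathbb P_{r+1}$ is finite locally free of degree $p$. It satisfies $f\sigma_r=\sigma_{r+1}$ and $f^{-1}W_{r+1}=W_r$. So $f_*$ makes the fibre sequences
$$K^{\mathcal S}(\mathbb P_r\text{ on }\sigma_r)\to K^{\mathcal S}(\mathbb P_r)\to K^{\mathcal S}(W_r)\tag{5}$$
of Theorem 4.3 into a direct system. Put $c_r=\sum_{i=0}^{p-1}[L]^{ip^r}$. It divides $\sum_{i<p^{r+1}}[L]^i$, so it is a unit.

*Step 1: the functor $\sigma_*:\mathcal C(X)\to\operatorname{colim}_r\mathcal C_{\sigma_r}(\mathbb P_r)$ is an equivalence.* For $P,Q\in\operatorname{Perf}(X)$ we have
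$$\operatorname{map}(\sigma_{r*}P,\sigma_{r*}Q)=\operatorname{map}(P\otimes\sigma_r^*\sigma_{r*}\mathcal O,Q).$$
The fibre of the counit $\sigma_r^*\sigma_{r*}\mathcal O\to\mathcal O$ is $N_r[1]$, where $N_r$ is the conormal line bundle. So the cofibre of $\operatorname{map}(P,Q)\to\operatorname{map}(\sigma_{r*}P,\sigma_{r*}Q)$ is $\operatorname{map}(P\otimes N_r[1],Q)$.

The transition map on these cofibres is induced by the conormal map $N_{r+1}\to N_r$ of $f$. This is zero, since locally $f$ is $z\mapsto z^p$. Thus $\sigma_*$ is fully faithful in the colimit, first on $\operatorname{Perf}$ and hence on $\mathcal C$.

The right adjoint of $\sigma_{r*}$ is $\sigma_r^*$ up to a twist and a shift. It is conservative on $D_{\sigma_r}(\mathbb P_r,A)$, by the Koszul argument in Proposition 4.2. By (G) for $X$, the objects of $\sigma_{r*}\mathcal C(X)$ are compact generators of this category. So they thickly generate $\mathcal C_{\sigma_r}(\mathbb P_r)$. As $\mathcal C(X)$ is idempotent complete, the claim follows.

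*Step 2: the map $K_*^{\mathcal S}(X)\to\operatorname{colim}_rK_*^{\mathcal S}(W_r)$ is bijective.* We have $[\sigma_{r*}\mathcal O]=1-[\mathcal O(-1)]$. The projective bundle formula therefore gives
$$(\sigma_{r*},\pi_r^*):K_*^{\mathcal S}(X)^2\xrightarrow{\sim}K_*^{\mathcal S}(\mathbb P_r).$$
By Step 1 and (5), $\operatorname{colim}_r\operatorname{coker}(\sigma_{r*})\cong\operatorname{colim}_rK^{\mathcal S}_*(W_r)$. Each cokernel is identified with $K_*^{\mathcal S}(X)$ by $\pi_r^*$.

The bundles $\mathcal O$ and $\mathcal O(p-1)$ have the same class modulo the image of $\sigma_{r*}$. Also $f_*\mathcal O(p-1)=\pi_{r+1}^*\operatorname{Sym}^{p-1}E_r$, since locally the monomials of degree $p-1$ form a basis. So the transition map on cokernels is multiplication by $[\operatorname{Sym}^{p-1}E_r]=c_r$, which is a unit.

*Step 3: each $f_*:K_*^{\mathcal S}(W_r)\to K_*^{\mathcal S}(W_{r+1})$ is injective.* Filter the structure sheaf of $W_r\times_{W_{r+1}}W_r$ by powers of the ideal of the diagonal. The quotients are $\Omega^{\otimes i}$ for $0\le i<p$, where $\Omega=\Omega_{W_r/X}$ is the pullback of $L^{p^r}$. By base change and additivity, $f^*f_*$ is multiplication by $c_r$.

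So the composite $K_*^{\mathcal S}(X)\to K_*^{\mathcal S}(W)\to\operatorname{colim}_rK_*^{\mathcal S}(W_r)$ is bijective and its second map is injective. Hence the first map is bijective. ∎

**Proof of Theorem C.** The map $[Y/B]\to X$ is a flag bundle. The projective bundle formula gives $K_*([Y/B])=R(T)\otimes_{R(\mathrm{GL}_n)}K_*(X)$, and shows that $R(T)$ is free over $R(\mathrm{GL}_n)$ on $n!$ monomials.

Remove the positive roots one at a time, in order of increasing height. This gives subgroups $B=B_0\supset B_1\supset\dots\supset B_N=T$. The group $B_i$ acts on $B_i/B_{i+1}\cong\mathbb A^1$ by affine transformations whose linear part is a root.

Take for $E$ the $B_i$-module of affine-linear functions on this line. Then $[Y/B_{i+1}]\to[Y/B_i]$ has the form considered in Proposition 5.1, with $[L]=x_a/x_b$ for some $a\ne b$. By (1), the element $1+[L]+\dots+[L]^{q-1}$ divides $[\mathrm{St}_q]$ in $R(B_i)=R(T)$. All these stacks are locally resolvable by (F5), and are tamed by the Steinberg modules. So Proposition 5.1 applies at each step. ∎

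As in [KR], let $KH(X)=\operatorname{colim}_{\Delta^{op}}K(X\times\Delta^\bullet)$.

**Corollary 5.2.** *Consider locally resolvable stacks $X=[Y/\mathrm{GL}_n]$, with $Y$ a separated algebraic space of finite type over a field of characteristic $p$.*

1. *$KH[\mathrm{St}^{-1}]$ takes Nisnevich squares and representable abstract blow-up squares of such stacks to cartesian squares. In particular, it is invariant under nilpotent thickenings.*
2. *$K(X)[\mathrm{St}^{-1},1/p]\simeq KH(X)[\mathrm{St}^{-1},1/p]$, and this theory is invariant under vector bundle projections.*
3. *If $Y$ is a scheme, then $K_i(X)[\mathrm{St}^{-1}]=0$ for $i<-\dim Y$.*

*Proof.* By Theorem C, $K(X)[\mathrm{St}^{-1}]$ is a direct summand of $K([Y/T])[\mathrm{St}^{-1}]$, naturally in $Y$. The same follows for $KH$.

The stack $[Y/T]$ has affine diagonal and stabilizers of multiplicative type. On such stacks $KH$ satisfies cdh descent [HK, Theorem 1.2]. Also $K_i([Y/T])=0$ for $i<-\dim Y$ [BKRS, Theorem D and the example following it]. This proves (1) and (3).

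For (2), apply Proposition 5.1 with $E=\mathcal O^2$, after adding $\mathcal O^{\oplus p}$ to the taming set. This gives $\mathbb A^1$-invariance, and hence the comparison with $KH$. Invariance for vector bundles follows from the scaling homotopy. ∎

## 6. Proof of Corollary D

If $G\subset\mathrm{GL}_n$ is unipotent, every $G$-module is filtered by trivial modules. So $[\mathrm{St}_q]=q^{n(n-1)/2}$ in $R(G)$, and Theorem A applies.

Now let $X$ be a separated Deligne–Mumford quotient stack of finite type. It is locally resolvable. Choose a vector bundle $E$ of rank $n$ on which all stabilizers act faithfully. Let $X'\to X$ be its flag bundle, with tautological line bundles $L_1,\dots,L_n$. Let $M$ be the coarse space of $X'$.

Étale-locally on $M$, the stack $X'$ is $[\operatorname{Spec}R/\Gamma]$ with $\Gamma$ a finite group [AV, Lemma 2.2.3]. If $e$ generates $L_i$ along an orbit, then $\bigotimes_{g\in\Gamma}ge$ is an invariant generator of $L_i^{|\Gamma|}$ near that orbit. So there is $N>0$ such that each $L_i^N$ descends to $M$.

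For a line bundle $L$ on $M$, the class $[L]-1$ is nilpotent. This is standard for affine schemes, and follows for $M$ by Nisnevich descent. Hence each $[L_i]^N-1$ is nilpotent in $K_0(X')$.

Write $N=p^am$ with $p\nmid m$. Use the $a$-th Frobenius pullback of $E$ to define the map $X\to B\mathrm{GL}_n$. This map is representable, because the stabilizers are étale and so still act faithfully. In $K_0(X')$, formula (1) writes $[\mathrm{St}_q]$ as a unit times a product of elements
$$1+u+\dots+u^{q-1},\qquad u=([L_i]/[L_j])^{p^a}.$$

In any residue field of $K_0(X')[1/p]$ we have $u^m=1$. If the displayed sum vanished there, then $u^q=1$, so $u=1$, and the sum would be $q\ne0$. Thus $[\mathrm{St}_q]$ is a unit in $K_0(X')[1/p]$. This ring is finite free of positive rank over $K_0(X)[1/p]$, so $[\mathrm{St}_q]$ is a unit in $K_0(X)[1/p]$. Now apply Theorem A. ∎

The same choice of presentation shows that Corollary 5.2(1) and (2) hold for these Deligne–Mumford stacks after inverting only $p$.

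## 7. Optimality: proof of Theorem B

### An obstruction to descent

**Lemma 7.1.** *Let $X=[Y/G]$ with $Y$ affine of finite type over a field. Let $X=X_0\cup X_1$ be an open cover with intersection $X_{01}$. Let $\theta:\operatorname{Perf}(X_{01})\to\mathcal T$ be a triangulated functor that kills the restrictions of all vector bundles on $X_0$ and on $X_1$. Let $I$ be the image of*
$$\pi_0\big(K(X_0)\sqcup_{K(X)}K(X_1)\big)\to K_0(X_{01}).$$
*Then $I$ is a $K_0(X)$-submodule, and $\theta$ maps it to zero in $K_0(\mathcal T)$.*

*Proof.* The map from the pushout is $K(X)$-linear. Perfect complexes on $X_i$ are represented by bounded complexes of vector bundles, by the resolution property; see [KR, §§2.3, 3.1], where niceness is not used. So the restriction functors land in the thick subcategory $\ker\theta$. The map from the pushout therefore factors through $K(\ker\theta)$. ∎

### Proof of Theorem B(1)

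Theorem A gives (c)⇒(a), and excision gives (a)⇒(b). Assume (b). We may suppose $n\ge2$. Fix $q=p^s$ with $s\geq1$, and put $b=q/p$ and $\alpha=x_1/x_2$. We prove:

$(*)$ *some element of $\Sigma$ is divisible in $R(T)$ by $(\alpha^q-1)/(\alpha^b-1)$.*

This suffices. Elements of $\Sigma$ are symmetric, so $(*)$ holds for every root and every $s$. By (1), every $[\mathrm{St}_{p^s}]$ is then a unit in $\Sigma^{-1}R(T)$. It is a unit in $\Sigma^{-1}R(\mathrm{GL}_n)$ because the extension is finite free.

Let $G=\mathrm{GL}_2\times\mathbb G_m^{n-2}\subset\mathrm{GL}_n$. For an affine $G$-scheme $Y$, the scheme $\mathrm{GL}_n\times^GY$ is affine and has quotient stack $[Y/G]$. So $\Sigma^{-1}K$ satisfies Mayer–Vietoris for $G$.

Let $B'=T\ltimes\mathbb G_a$ be the upper triangular subgroup of $G$, and let $H=T\ltimes\alpha_q\subset B'$. Let $V=\langle e_1,e_2\rangle$ be the standard module of $\mathrm{GL}_2$. A superscript $(r)$ denotes the $r$-th Frobenius twist.

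**The scheme.** Let
$$C=\{v^{\otimes q}\otimes v'\}\subset V^{\otimes q}\otimes V^{(s)}\otimes{\det}^{-q}$$
be the affine cone over the Segre–Veronese embedding of $\mathbb P^1\times\mathbb P^1$. The function
$$h(v^{\otimes q}\otimes v')=v_1^qv_2'-v_2^qv_1'$$
is the restriction of a linear form, and is $G$-invariant on $C$. The point $w=e_1^{\otimes q}\otimes e_2^{(s)}$ is fixed by $H$, and $h(w)=1$. Put
$$Y=\{(c,t)\in C\times\mathbb A^1:h(c)=t(t-1)\}.$$

This affine threefold has $G$-fixed points $y_0=(0,0)$ and $y_1=(0,1)$. They are joined by the pointwise $H$-fixed curve
$$\gamma(t)=(t(t-1)w,\,t).$$
Let $X=[Y/G]$, $X_0=[(Y\setminus y_1)/G]$ and $X_1=[(Y\setminus y_0)/G]$.

On $X_{01}$ we have $c\ne0$. The line spanned by $v$ defines a map $X_{01}\to[\mathbb P^1/G]=BB'$, and hence an $R(G)$-linear map $\iota:R(T)\to K_0(X_{01})$. The generic point of $\gamma$ gives a map $\eta:BH_{k(t)}\to X_{01}$. Its composite to $BB'$ is induced by the inclusion $H\subset B'$.

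**The functor.** On an $H$-module $N$, write the action of $a\in\alpha_q$ as $\sum_{i<q}a^i\delta_i$, and put $\delta=\delta_b$. Then $\delta^p=0$, and $\delta$ multiplies weights by $\alpha^b$. Let $N_j$ be the weight space of weight $x_1^b\alpha^j$. Define a complex
$$\Theta(N):\quad\cdots\to N_{-b}\xrightarrow{\ \delta\ }N_0\xrightarrow{\delta^{p-1}}N_{q-b}\xrightarrow{\ \delta\ }N_q\xrightarrow{\delta^{p-1}}\cdots$$
with $N_0$ in degree $0$.

This construction is exact in $N$. It makes sense over any $k$-algebra and commutes with base change. It takes finitely generated projective modules to bounded complexes of such modules.

**Claim.** *If $N$ is a finite-dimensional $G$-module, then $\Theta(N)$ is acyclic.*

By exactness we may assume that $N$ is simple. By Steinberg's tensor product theorem [J, II.3.17], $N$ is a character of $G$ tensored with $\bigotimes_r(\operatorname{Sym}^{i_r}V)^{(r)}$, where $0\le i_r<p$.

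For a weight $\lambda$, put $m(\lambda)=\lambda_1-\lambda_2$. Filter all factors with $r\ne s-1$ by characters of $B'$. This reduces the claim to the $B'$-modules
$$(\operatorname{Sym}^iV)^{(s-1)}\otimes\chi,\qquad0\le i<p,\quad m(\chi)=m'+aq,\quad|m'|<b,\quad a\in\mathbb Z.$$

The weights used by $\Theta$ are those in $x_1^b\alpha^{\mathbb Z}$ with $m\equiv\pm b\pmod{2q}$. So $\Theta$ vanishes on the module above unless its weights lie in this coset and $m'=0$.

In that case the weight spaces are lines, with $m=aq+cb$ for $c=-i,-i+2,\dots,i$. Since $i<p$, the operator $\delta$ maps each line isomorphically to the next. The interval $|m-aq|\le(p-1)b$ contains exactly two integers congruent to $\pm b$ modulo $2q$. They are $aq\pm b$ if $a$ is even, and $aq\pm(p-1)b$ if $a$ is odd.

By symmetry, either neither of these occurs as a weight or both do. If both do, the complex consists of two lines joined by an isomorphism. This proves the claim.

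**Conclusion.** Let $\theta=\Theta\circ\eta^*:\operatorname{Perf}(X_{01})\to\operatorname{Perf}(k(t))$, where $\Theta$ is extended to complexes by totalization.

Let $E$ be a vector bundle on $X_0$. Then $\Theta(\gamma^*E)$ is a bounded complex of vector bundles on $\mathbb A^1\setminus\{1\}$. Its fibre at $0$ is $\Theta(E_{y_0})$, which is acyclic by the claim. Hence its generic fibre is acyclic, that is, $\theta(E)=0$. The same argument works for $X_1$, so Lemma 7.1 applies.

By (b), the module $K_0(X_{01})/I$ is $\Sigma$-torsion. Since $R(T)$ is finite over $R(\mathrm{GL}_n)$, some $\sigma\in\Sigma$ satisfies $\iota(\sigma R(T))\subset I$.

Let $\varphi:R(T)\to\mathbb Z$ be the Euler characteristic of $\theta\circ\iota$. Then $\varphi(\sigma R(T))=0$. Explicitly,
$$\varphi(x_1^b\alpha^j)=\begin{cases}1&j\equiv0\pmod q,\\-1&j\equiv-b\pmod q,\end{cases}$$
and $\varphi$ vanishes on all other characters.

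Write $\sigma=\sum_\mu\mu\,g_\mu(\alpha)$, where $\mu$ runs over representatives of the characters modulo $\alpha^{\mathbb Z}$. Consider the equations $\varphi(\sigma\mu^{-1}x_1^b\alpha^j)=0$ for all $j$. They say that the coefficients of $g_\mu$ in $\mathbb Z[\alpha]/(\alpha^q-1)$ are invariant under a shift by $b$. So $\alpha^q-1$ divides $(\alpha^b-1)g_\mu$ for every $\mu$. This proves $(*)$. ∎

### Proof of Theorem B(2)

If $G$ is linearly reductive, use [KR], or Theorem 4.3 with $\mathcal S=\emptyset$.

Suppose it is not. By Nagata's theorem, either $G^0_{\bar k}$ is not of multiplicative type, or $p$ divides the number of geometric components. In the first case $G_{\bar k}$ contains $\alpha_p$; for both facts see [DG, IV, §3, no. 3]. In the second case, lift an element of order $p$ from the component group. The unipotent part of the lift is nontrivial and has $p$-power order.

So, over a finite extension $k'$, there is a subgroup $H\subset G_{k'}$ isomorphic to $\alpha_p$ or $\mathbb Z/p$. Put
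$$Y=\operatorname{Spec}k'[t,\varepsilon]/(\varepsilon^p),\qquad X=BH\times_{k'}Y.$$
Then $X$ is the quotient by $G$ of the affine finite type $k$-scheme $(G_{k'}/H)\times_{k'}Y$. Let $X_0=\{t\ne1\}$ and $X_1=\{t\ne0\}$. For either group $H$, a vector bundle on an open substack of $X$ is a vector bundle on the corresponding open of $Y$, together with an endomorphism $u$ satisfying $u^p=0$.

Let $\Omega$ be an algebraic closure of $k'(t)$, and let $\Lambda=\Omega[\varepsilon,u]/(\varepsilon^p,u^p)$. This is the group algebra of $(\mathbb Z/p)^2$. Base change to $\Omega$ gives a functor
$$\operatorname{Perf}(X_{01})\to D^b(\operatorname{mod}\Lambda)\to\operatorname{stmod}\Lambda.\tag{6}$$

The *rank variety* of a finite-dimensional $\Lambda$-module is the closed set of $[z]\in\mathbb P(\Omega\varepsilon+\Omega u)$ such that the module is not free over $\Omega[z]/(z^p)$. We use two standard facts [Ca], [Be, Chapter 5]. A nonprojective indecomposable module has nonempty connected variety. There are no nonzero stable maps between modules with disjoint varieties.

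So the stable category of modules with finite variety is the direct sum of the triangulated subcategories $\mathcal T_x$, where $\mathcal T_x$ consists of the modules with variety contained in $\{x\}$.

Vector bundles on $X_{01}$ give modules that are free over $\Omega[\varepsilon]/(\varepsilon^p)$. Their varieties miss $[\varepsilon]$ and are therefore finite. Thus (6) lands in $\bigoplus_x\mathcal T_x$. Let $\theta$ be its component at $[z]$, where
$$z=\varepsilon-t(t-1)u.$$

Let $E$ be a vector bundle on $X_0$. At $t=0$ the operator $z$ equals $\varepsilon$, so the fibre there is free over $k'[z]/(z^p)$. Freeness means that $z^{p-1}$ has the largest possible rank, which is an open condition on $t$. Hence $\theta(E)=0$. The same holds for $X_1$, using $t=1$.

By Lemma 7.1, Mayer–Vietoris would force $\theta$ to vanish on $K_0(X_{01})$. But consider the line bundle $\mathcal O$ on $X_{01}$ with $u=\varepsilon/(t(t-1))$. It maps to $\Lambda/(z)$, which has variety $\{[z]\}$ and dimension $p$. Projective $\Lambda$-modules are free, so dimension defines a homomorphism $K_0(\mathcal T_{[z]})\to\mathbb Z/p^2$. It is nonzero on this class. So Mayer–Vietoris fails. ∎
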